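\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,enumerate}
\usepackage[body={16cm,22.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bb}{\bm b}
\newcommand{\bx}{\bm x}
\newcommand{\bF}{\bm F}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\imG}{im_G}

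\begin{document}

\title[Dipoles and existence for energies of neo-Hookean type]{Dipoles and the existence of minimisers for energies of neo-Hookean type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence of minimisers, among three-dimensional deformations without cavitation, for stored energies close to the neo-Hookean one. For homogeneous isotropic polyconvex materials of this kind we prove a dichotomy. A Baire-generic material has minimisers for all smooth domains and boundary data, although the admissible class is not compact. For a dense set of materials, on the contrary, there are smooth data for which no minimiser exists and every minimising sequence, even one made of diffeomorphisms, creates a dipole. The same dichotomy holds in the axisymmetric class for neo-Hookean materials with a continuous shear modulus. The counterexamples rest on a new explicit dipole with bounded Jacobian and an optimal recovery sequence of smooth diffeomorphisms.
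\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The compressible neo-Hookean model assigns to a deformation $\bu$ of a body $\Om\subset\R^3$ the energy density $|D\bu|^2+H(\det D\bu)$, where $H:(0,\infty)\to[0,\infty)$ is convex and
\begin{equation}\label{eq:H}
\lim_{J\to0}H(J)=\lim_{J\to\infty}\frac{H(J)}{J}=\infty .
\end{equation}
We assume \eqref{eq:H} throughout. A \emph{datum} is a triple $(\Om,\tOm,\bb)$ formed by a bounded domain $\Om$, a smooth domain $\tOm\Subset\Om$, and an orientation-preserving $C^2$ diffeomorphism $\bb$ defined near $\overline\Om$. Competitors have to agree with $\bb$ outside $\tOm$, so we write
\[
E(\bu)=\int_{\tOm}\bigl[|D\bu|^2+H(\det D\bu)\bigr]\dd\bx .
\]
Cavitation is excluded by the \emph{divergence identities}
\begin{equation}\label{eq:div}
\operatorname{Div}\bigl((\adj D\bu)\,\bm g\circ\bu\bigr)=(\operatorname{div}\bm g)\circ\bu\,\det D\bu\quad\text{in }\Om,\qquad \bm g\in C^1_c(\R^3,\R^3).
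\end{equation}
The resulting class of regular deformations is
\begin{multline*}
\A^r:=\{\bu\in H^1(\Om,\R^3):\ \bu=\bb\text{ in }\Om\setminus\tOm,\ \bu\text{ is one-to-one a.e.},\\
\det D\bu>0\text{ a.e.},\ E(\bu)<\infty,\text{ and \eqref{eq:div} holds}\}.
\end{multline*}
Since the choice of the class is part of the model, we also consider more restrictive ones. Let $\A^d\subset\A^r$ consist of the $C^1$ diffeomorphisms of $\Om$ onto $\bb(\Om)$. Let $\A^w$ be the intersection of $\A^r$ with the smallest weakly sequentially closed subset of $H^1$ containing $\A^d$. For axisymmetric data, the classes $\A^d_s\subset\A^w_s\subset\A^r_s$ are defined in the same way using only axisymmetric maps. We call these six the \emph{standard classes}.

The existence theorems that descend from Ball's work \cite{Ball} need more coercivity than $E$ has, for instance a power $p>2$ of the gradient \cite{MuSp} or a superlinear function of its cofactor \cite{HeMo}. The obstruction was found by Conti and De Lellis \cite{CDL}. A sequence of regular maps with bounded energy can converge weakly to a \emph{dipole}: a map that opens a cavity at one point and fills it with material issuing from another point. A dipole violates \eqref{eq:div} and the invertibility condition INV of \cite{MuSp}, and its inverse has a jump.

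Existence results have so far been obtained by removing this obstruction. Henao and Rodiac \cite{HeRo} treat axisymmetric bodies that stay away from the axis. Dole\v zalov\'a, Hencl and Mal\'y \cite{DHM} show that weak limits of homeomorphisms keep INV when $H(J)\ge J^{-2}$, and that the exponent $2$ cannot be lowered; see \cite{DHMo,Kal} for the consequences on existence. For weaker $H$, Barchiesi, Henao, Mora-Corral and Rodiac \cite{BHMR1,BHMR3} minimise the functional
\[
F(\bu):=E(\bu)+2\|D^s\bu^{-1}\|
\]
over a larger class $\B$ of maps with $BV$ inverse. In \cite{BHMR2} they prove that $F$ is the relaxed energy at the map of Conti and De Lellis, and they conjecture that $E$ attains its minimum in $\A^r_s$. In \cite{BHMR4} they obtain a Lavrentiev gap between $\A^r$ and its weak closure. That gap concerns $E$ without the singular term, so it does not say whether a minimising sequence of regular maps ever creates a dipole.

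We answer this question for a generic set, and in the opposite sense for a dense set, of materials around the neo-Hookean one. Consider
\[
E_Q(\bu):=\int_{\tOm}\bigl[Q(\bx,D\bu)+H(\det D\bu)\bigr]\dd\bx,
\]
with $Q$ in one of the following Banach spaces.
\begin{itemize}
\item $X_1$, the \emph{generalised neo-Hookean materials}: $Q=\Psi(|\bF|^2)$, where $\Psi\in C^2([0,\infty))$, $\Psi(0)=0$, $\Psi'(I)$ has a finite limit and $I\Psi''(I)\to0$ as $I\to\infty$. The norm is
\[
\|Q\|=\sup_{I\ge0}\bigl(|\Psi'(I)|+(1+I)|\Psi''(I)|\bigr).
\]
\item $X_2$, the \emph{neo-Hookean materials with a variable shear modulus}: $Q=\mu(r)|\bF|^2$, where $r$ is the distance from $\bx$ to the $x_3$-axis and $\mu$ is continuous and bounded. The norm is $\|Q\|=\sup|\mu|$.
\end{itemize}
Let $\M_i\subset X_i$ be the open ball of centre $|\bF|^2$ and radius $1/4$. For $Q\in\M_i$ the stored energy is isotropic, frame-indifferent and polyconvex, and $Q$ has exactly quadratic growth. Hence the sequences of bounded energy are the same as for $E$, and so is the lack of compactness.

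\smallskip
\emph{The first aim} is to show that minimising sequences can create dipoles, and that restricting the class does not prevent it. We suppose that
\begin{equation}\label{eq:a}
H(J)\le CJ^{-a}\quad\text{for }0<J\le1,\qquad\text{with some }0<a<2 .
\end{equation}
This covers the usual choices, such as $H(J)=J^2-2\log J$ or $H(J)=J^2+J^{-1}$.

\begin{theorem}\label{th:non}
Assume \eqref{eq:a}. Let $i\in\{1,2\}$, $Q_0\in\M_i$ and $\e>0$. There exist an axisymmetric datum of class $C^\infty$ and $Q\in\M_i$ with $\|Q-Q_0\|<\e$ such that, in each of the six standard classes:
\begin{enumerate}[i)]
\item $E_Q$ does not attain its infimum;
\item every weak limit $\bu$ of a minimising sequence has $\bu^{-1}\in BV$ and $D^s\bu^{-1}\neq0$.
\end{enumerate}
Moreover, $Q=Q_0$ for $|\bF|\le1/\e$ if $i=1$, and $Q=Q_0$ for $r\ge\e$ if $i=2$.
\end{theorem}

For $Q_0=|\bF|^2$ and $i=1$, the material obtained is homogeneous and smooth, and it coincides with the neo-Hookean one up to any prescribed strain. For $i=2$, the theorem says that the axisymmetric conjecture of \cite{BHMR2} becomes false after an arbitrarily small continuous change of the shear modulus. In the proof, the standard classes may be replaced by any finite number of classes lying between $\A^d_s$ and $\A^r$, such as homeomorphisms or bi-Lipschitz maps.

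The bound $a<2$ is sharp for limits of diffeomorphisms. Indeed, if $H$ is doubling and $H(J)\ge J^{-2}$, these limits satisfy INV \cite{DHM} and are then regular \cite{Kal}. So the threshold found in \cite{DHM} for compactness is also a threshold for the behaviour of minimising sequences. For maps into $\mathbb S^2$, a minimiser of the relaxed energy with a nontrivial connection was found by Martinazzi \cite{Mar}.

\smallskip
\emph{The second aim} is to show that the materials of Theorem \ref{th:non} are exceptional. Here we use the doubling condition
\begin{equation}\label{eq:doub}
H(2J)+H(J/2)\le C\bigl(1+H(J)\bigr)\qquad\text{for all }J>0,
\end{equation}
and no lower bound on the rate of blow-up in \eqref{eq:H}.

\begin{theorem}\label{th:gen}
Assume \eqref{eq:doub}. There is a dense $G_\delta$ set $\mathcal G_1\subset\M_1$ such that the following holds for every $Q\in\mathcal G_1$, every datum and every standard class $\C$ defined for that datum.
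\begin{enumerate}[i)]
\item Every minimising sequence in $\C$ has a subsequence that converges weakly to some $\bu\in\A^r$ with $E_Q(\bu)\le\inf_\C E_Q$.
\item If $\C$ is $\A^r$, $\A^w$, $\A^r_s$ or $\A^w_s$, then $\bu$ minimises $E_Q$ in $\C$ and the convergence is strong in $H^1$.
\end{enumerate}
The same is true for $Q$ in a dense $G_\delta$ set $\mathcal G_2\subset\M_2$, for all axisymmetric data and the three axisymmetric classes.
\end{theorem}

The set $\mathcal G_i$ does not depend on the domain or on the boundary values. Thus, for the usual functions $H$, the statement that minimisers exist for all data is true for a residual set of materials and false for a dense set.

We stress what is not proved. The material $Q=|\bF|^2$ lies in the closure of both sets, and we do not decide to which it belongs. In particular, the conjecture of \cite{BHMR2} with constant modulus is not settled here. What Theorem \ref{th:non} shows is that no proof of it can be stable under small perturbations in $X_1$ or $X_2$. For $E$ itself we record, in Proposition \ref{pr:load}, that a unique minimiser exists in three dimensions under a generic dead load in $H^{-1}$.

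\smallskip
\emph{The third aim} is to construct the dipole on which Theorem \ref{th:non} rests. The dipole studied in \cite{BHMR2,BHMR4} has unbounded Jacobian, and it has finite energy only when $H$ grows slowly at both ends; the assumptions in \cite{BHMR4} are $a<1/3$ and growth of order less than $3/2$ at infinity. The example of \cite{DHM} reaches every $a<2$. We need that full range together with arbitrary growth at infinity, smooth approximations and the optimal energy.

\begin{theorem}\label{th:dip}
Assume \eqref{eq:a}. There exist a compact connected axisymmetric null set $K$, a bounded open set $N\supset K$, a closed surface of revolution $\Gamma$ and an axisymmetric map $\bu_0\in H^1_{\rm loc}(\R^3,\R^3)$ with the following properties.
\begin{enumerate}[i)]
\item $\bu_0$ is a smooth orientation-preserving diffeomorphism of $\R^3\setminus K$ onto $\R^3\setminus\Gamma$. In $N$, the function $\det D\bu_0$ is bounded and $H(\det D\bu_0)$ is integrable.
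\item The traces of $\bu_0^{-1}$ on the two sides of $\Gamma$ are $(0,0,0)$ and $(0,0,-1)$.
\item Let $G$ be a smooth axisymmetric open set with $K\subset G\subset N$. There are smooth axisymmetric diffeomorphisms $\bv_n$ of $\R^3$, equal to $\bu_0$ outside $G$, such that $\bv_n\wto\bu_0$ in $H^1(G,\R^3)$ and
\[
\int_GH(\det D\bv_n)\to\int_GH(\det D\bu_0),\qquad \int_G|D\bv_n|^2\to\int_G|D\bu_0|^2+2\Ha^2(\Gamma).
\]
\item There are radii $r_n\to0$ such that $\int_{\{r<r_n,\ -1<x_3<0\}}|D\bv_n|^2\to2\Ha^2(\Gamma)$.
\end{enumerate}
\end{theorem}

Together with the lower bound of \cite{BHMR3}, this shows that the relaxed energy of $\bu_0$ is $F(\bu_0)$ in every standard class. The approximating maps are compositions of a volume-preserving map, given by a generating function, with a map that pinches a disc. As in \cite{BHMR2}, the optimal constant is reached by making the horizontal slices almost conformal.

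To deduce Theorem \ref{th:non}, we freeze $\bu_0$ outside a thin neighbourhood of $K$. This choice of boundary data is taken from \cite{BHMR4}, and it has a precedent in Hardt and Lin \cite{HL}. For such data, creating the dipole is almost optimal, and lowering the modulus slightly at infinite strain would make it strictly optimal. However, the modulus has to be lowered at finite strains, where regular maps profit from the change as well. We therefore spread the decrease over a lacunary sequence of scales, and a concavity argument shows that it always pays to concentrate further. No regularity of minimisers is used, and the scales are not explicit.

Section \ref{se:not} fixes the notation and recalls the results that we use. Theorems \ref{th:dip}, \ref{th:non} and \ref{th:gen} are proved in Sections \ref{se:dip}, \ref{se:non} and \ref{se:gen}, respectively.

\section{Notations and definitions}\label{se:not}

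Matrices carry the Frobenius norm. The singular part of the derivative of a $BV$ map is denoted by $D^s$, its total mass by $\|D^s\cdot\|$, and the density of the absolutely continuous part by $\nabla$. In both spaces $X_i$ we have $|Q(\bx,\bF)|\le\|Q\|\,|\bF|^2$. If $Q\in\M_i$, then
\begin{equation}\label{eq:Q}
\tfrac34|\bF|^2\le Q(\bx,\bF)\le\tfrac54|\bF|^2,\qquad \bF\mapsto Q(\bx,\bF)-\tfrac12|\bF|^2\ \text{ is convex}.
\end{equation}
For $i=1$ the convexity holds because the Hessian of $\Psi(|\bF|^2)$ is bounded below by $2\Psi'-4I|\Psi''|\ge1$, where $I=|\bF|^2$.

\subsection{Axisymmetry}
Write $\bx=(\bx',z)$, $r=|\bx'|$ and $s=r^2/2$. We identify axisymmetric sets with subsets of the half-plane $\Pi=[0,\infty)\times\R$ of the variables $(s,z)$. Then $\mathrm d\bx=2\pi\dd s\dd z$. A map $\bu$ is axisymmetric if $\bu(\bx)=(R\,\bx'/r,Z)$, where $R\ge0$ and $Z$ depend only on $(s,z)$. We identify it with the planar map $(S,Z)$, where $S=R^2/2$. With gradients taken in $\bx$,
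\begin{equation}\label{eq:axi}
\det D\bu=\frac{\p(S,Z)}{\p(s,z)},\qquad |D\bu|^2=|\nabla R|^2+|\nabla Z|^2+\frac Ss .
\end{equation}
If $(S,Z)$ is smooth and $S/s$ is smooth and positive, then $\bu=(\sqrt{S/s}\,\bx',Z)$ is smooth across the axis.

\subsection{Regular maps and their inverses}
The geometric image $\imG(\bu,\Om)$ is the image of the full-measure set of points where $\bu$ is approximately differentiable with nonzero Jacobian; see \cite{BHMR3}. The class $\B$ consists of the maps $\bu\in H^1(\Om,\R^3)$ that agree with $\bb$ outside $\tOm$, are one-to-one a.e., and satisfy
\begin{gather*}
\det D\bu\ne0\text{ a.e.},\qquad H(|\det D\bu|)\in L^1,\\
\imG(\bu,\Om)=\bb(\Om)\text{ a.e.},\qquad \bu^{-1}\in BV(\bb(\Om),\R^3).
\end{gather*}
For these maps $\nabla\bu^{-1}\circ\bu=(D\bu)^{-1}$ a.e. We use the following results.

\begin{proposition}[{\cite[Lemma 2.10 and Theorem 1.1]{BHMR3}}]\label{pr:B}\leavevmode
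\begin{enumerate}[a)]
\item $\A^r$ is the set of $\bu\in\B$ with $\det D\bu>0$ a.e.\ and $D^s\bu^{-1}=0$.
\item If $\bu_n\in\A^r$, $\sup_nE(\bu_n)<\infty$ and $\bu_n\wto\bu$ in $H^1$, then $\bu\in\B$ and $F(\bu)\le\liminf_nE(\bu_n)$.
\end{enumerate}
\end{proposition}

\begin{proposition}[{\cite[Theorems 2 and 3]{HeMo}}]\label{pr:closed}
Let $\bu_n\in\A^r$ satisfy $\sup_nE(\bu_n)<\infty$ and $\bu_n\wto\bu$ in $H^1$. If $(\cof D\bu_n)_n$ is equi-integrable, then $\bu\in\A^r$ and $\det D\bu_n\wto\det D\bu$ in $L^1$.
\end{proposition}

In the last situation, both terms of $E_Q$ are lower semicontinuous along the sequence, by convexity.

\subsection{Measuring concentration}
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For $M\ge1$ define $\Theta_M\in X_i$ by
\[
\Theta_M:=\int_0^{|\bF|^2}\chi(I/M)\dd I\quad(i=1),\qquad \Theta_M:=\bigl(1-\chi(Mr)\bigr)|\bF|^2\quad(i=2),
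\]
and set $T_M(\bv):=\int_{\tOm}\Theta_M(\bx,D\bv)\dd\bx$. Thus $E_{Q+\eta\Theta_M}=E_Q+\eta T_M$. We have $\|\Theta_M\|\le c_0$ with $c_0$ independent of $M$. The quantity $T_M(\bv)$ is nonincreasing in $M$, and
\begin{equation}\label{eq:T}
0\le T_M(\bv)\le\int_{A_M(\bv)}|D\bv|^2\dd\bx ,
\end{equation}
where $A_M(\bv)$ is the subset of $\tOm$ on which $|D\bv|^2>M$ if $i=1$, and $r<2/M$ if $i=2$. As $M\to\infty$, the measure of $A_M(\bv)$ tends to zero uniformly on bounded subsets of $H^1$.

\begin{lemma}\label{le:equi}
Let $\bu_n\in\A^r$ have bounded energy and satisfy $\lim_{M}\limsup_nT_M(\bu_n)=0$. If $i=2$, suppose also that the $\bu_n$ are axisymmetric. Then $(\cof D\bu_n)_n$ is equi-integrable.
\end{lemma}

\begin{proof}
If $i=1$, then $\Theta_M\ge(|\bF|^2-2M)_+$, so $(|D\bu_n|^2)_n$ is equi-integrable.

Let $i=2$. The hypothesis controls the region near the axis, and away from the axis we argue as in \cite{HeRo}. Let $\bm w_n=(R_n,Z_n)$, regarded as a function of $(r,z)$. In cylindrical frames, each entry of $\cof D\bu_n$ is either $\det D\bm w_n$ or, up to sign, an entry of $(R_n/r)D\bm w_n$. The maps $\bu_n$ are uniformly bounded, so entries of the second kind are bounded in $L^2$ on $\{r\ge\delta\}$. Moreover, $\det D\bm w_n>0$ a.e.\ and $(\bm w_n)_n$ is locally bounded in $H^1$ in $\{r>0\}$. By M\"uller's theorem \cite{Mu}, $(\det D\bm w_n)_n$ is locally bounded in $L\log L$ there.
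\end{proof}

\section{A dipole with an optimal smooth recovery sequence}\label{se:dip}

In this section we prove Theorem \ref{th:dip}. Since $a<2$, we can fix $p\in(0,1)$ such that
\[
\alpha:=\frac p{1+p}<\frac12,\qquad \beta:=\frac{a(2-p)}{1+p}<1 .
\]

\subsection{Definition of the maps}
Let $\varphi(t)=e^{-1/t}$ for $t>0$ and $\varphi(t)=0$ for $t\le0$. Put $L=[-1,0]$ and
\[
g(z)=\varphi(z)+\varphi(-1-z),\quad V(z)=\int_0^zg,\quad \kappa(t)=c\,t\,\varphi(t-1),\quad h(t)=t\,\varphi(t-2).
\]
Both $g$ and $V$ vanish exactly on $L$. Choose $z_0>1$ with $|V(\pm z_0)|>1$ and let $B=[0,3)\times(-z_0,z_0)$. Fix $c>0$ so small that $z_0|\kappa''|\le1/4$ on $[0,3]$. For $(t,z)\in B$ we have the elementary bounds
\begin{equation}\label{eq:elem}
\begin{gathered}
g'^2\le Cg,\qquad |V|\le Cg,\qquad \kappa\le t\kappa',\qquad |h''|\le C\sqrt{h'},\\
\kappa'\le C(t-1)^{-2}\kappa\quad\text{if }t>1 .
\end{gathered}
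\end{equation}

A \emph{profile} is a smooth function $m$ on $[0,\infty)$ with $m'>0$ such that $m(t)/t$ is constant near $0$ and constant on $[1,\infty)$. Given a profile and $\lambda\ge0$, let $\kappa_\lambda=\kappa+\lambda m$. We introduce three maps of $\Pi$ into itself.

The first two are $X_\lambda(t,z)=(s,z)$ and $Y_\lambda(t,z)=(t,\zeta)$, where
\begin{equation}\label{eq:XY}
s=t\,g(z)+\kappa_\lambda(t),\qquad \zeta=V(z)+\kappa_\lambda'(t)\,z+1-t .
\end{equation}
They have the same Jacobian, namely
\[
w_\lambda:=\p_ts=\p_z\zeta=g(z)+\kappa_\lambda'(t).
\]

The third one is $P_\lambda(t,\zeta)=(S,Z)$, where $Z$ and $S$ are determined by
\begin{equation}\label{eq:P}
\zeta=Z\varrho^p,\qquad \varrho:=\bigl(Z^2+h'(t)+\lambda\bigr)^{1/2},\qquad S=t\bigl(Z^2+\varphi(t-2)+\lambda\bigr).
\end{equation}
For fixed $t$, the map $Z\mapsto\zeta$ is an increasing bijection of $\R$ whose derivative lies between $\varrho^p$ and $2\varrho^p$. For fixed $Z$ we have $\p_tS=\varrho^2$. Hence, where $\varrho>0$,
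\begin{equation}\label{eq:detP}
\tfrac12\varrho^{2-p}\le\det DP_\lambda\le\varrho^{2-p}.
\end{equation}
Notice also that
\begin{equation}\label{eq:Zrho}
|Z|\le|\zeta|^{1-\alpha}\le\varrho .
\end{equation}

Our deformations are
\[
\bu_\lambda:=P_\lambda\circ Y_\lambda\circ X_\lambda^{-1}.
\]
Let $\lambda>0$. Each of the steps $t\mapsto s$, $z\mapsto\zeta$, $\zeta\mapsto Z$ and $t\mapsto S$ is a bijection with positive derivative, the other variable being fixed. The ratios $s/t$ and $S/t$ are smooth and positive. Therefore $\bu_\lambda$ is a smooth axisymmetric diffeomorphism of $\R^3$. Since $Y_\lambda\circ X_\lambda^{-1}$ preserves area, $\det D\bu_\lambda$ equals $\det DP_\lambda$ at the corresponding point.

\subsection{The limit map}\label{ss:limit}
For $\lambda=0$ the profile plays no role. Set
\[
\mathcal R=[0,1]\times L,\qquad A=\{(t,1-t):0\le t\le1\},\qquad D=[0,2]\times\{0\}.
\]
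The weight $w_0$ vanishes exactly on $\mathcal R$, and $\varrho$ vanishes exactly on $D$. The same one-variable monotonicity as above gives the following.
\begin{itemize}
\item $X_0$ collapses $\mathcal R$ onto the segment $\{0\}\times L$ of the axis, and is a diffeomorphism between the complements.
\item $Y_0$ collapses $\mathcal R$ onto $A$, and is a diffeomorphism between the complements.
\item $P_0$ collapses $D$ to the origin, and is a diffeomorphism between the complements.
\end{itemize}
Define
\[
\widehat K:=\mathcal R\cup Y_0^{-1}(D),\qquad K:=X_0(\widehat K),\qquad \Gamma:=P_0(A).
\]
Then $\bu_0$ is a smooth orientation-preserving diffeomorphism of $\R^3\setminus K$ onto $\R^3\setminus\Gamma$. The maps $Y_0$ and $P_0$ are proper, so $|\bu_0(\bx)|\to\infty$ as $|\bx|\to\infty$. By the implicit function theorem, $\bu_\lambda\to\bu_0$ in $C^1_{\rm loc}(\R^3\setminus K)$ as $\lambda\to0$.

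The terms $V(z)$ and $\kappa'(t)z$ never have opposite signs. Hence $|V(z)|\le|1-t|\le1$ on $Y_0^{-1}(D)$, and $\widehat K\subset B$. For $\lambda$ small,
\begin{equation}\label{eq:trans}
\p_t\zeta=\kappa_\lambda''(t)z-1\le-\tfrac12\quad\text{in }B .
\end{equation}
Since also $\p_z\zeta\ge0$, the set $Y_0^{-1}(D)$ is the graph of a smooth function $t=t(z)$ over a compact interval, and it contains $\{1\}\times L$. Thus $K$ is compact, connected and of measure zero. We take
\[
N:=X_0(B)=\{|z|<z_0,\ s<3g(z)+\kappa(3)\}.
\]
This is an open neighbourhood of $K$, and $N\subset X_\lambda(B)$ for every $\lambda$.

The surface $\Gamma$ is generated by the curve
\begin{equation}\label{eq:Gamma}
Z_\Gamma(t)=(1-t)^{1-\alpha},\qquad R_\Gamma(t)=\sqrt{2t}\,(1-t)^{1-\alpha},\qquad0\le t\le1 .
\end{equation}
It is smooth except for a conical point at the origin. For $t<1$ we have $\zeta-(1-t)=V(z)$ and $s=tg(z)$. So, as $\Gamma$ is approached from one side or the other, $s\to0$ while $z\to0$ or $z\to-1$. This proves item ii) of Theorem \ref{th:dip}.

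\subsection{Computing the limit of the energies}
We use $(t,z)\in B$ as coordinates in the reference configuration, so that $\mathrm d\bx=2\pi w_\lambda\dd t\dd z$. Quantities involving $\bu_\lambda$ are evaluated at $X_\lambda(t,z)$.

\begin{lemma}\label{le:bounds}
For each profile there is $C$ such that, for all small $\lambda>0$ and a.e.\ in $B$,
\[
w_\lambda|D\bu_\lambda|^2\le C\bigl(|\zeta|^{-2\alpha}+|t-1|^{-2\alpha}\bigr),\qquad \det D\bu_\lambda\le C,\qquad H(\det D\bu_\lambda)\le C|\zeta|^{-\beta}.
\]
\end{lemma}

\begin{proof}
The functions $\zeta$, $Z$, $\varrho$ and $w_\lambda$ are bounded on $B$. By \eqref{eq:detP} and \eqref{eq:Zrho},
\[
\tfrac12|\zeta|^{(2-p)/(1+p)}\le\det D\bu_\lambda\le C .
\]
With \eqref{eq:a}, this gives the last two estimates. For the first one we treat separately the terms of \eqref{eq:axi}.

\underline{The terms $|\nabla R|^2$ and $|\nabla Z|^2$.}
Regard $t$ and $\zeta$ as functions of $\bx$. Differentiating \eqref{eq:XY} gives
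\begin{equation}\label{eq:grads}
w_\lambda\nabla t=\nabla s-tg'\nabla z,\qquad \nabla\zeta=w_\lambda\nabla z+(\kappa_\lambda''z-1)\nabla t .
\end{equation}
The functions $m$ and $tm'$ are comparable, so \eqref{eq:elem} yields $s\le Ctw_\lambda$. Since $|\nabla s|^2=2s$ and $\nabla s\perp\nabla z$,
\[
w_\lambda^2|\nabla t|^2=2s+t^2g'^2\le Ctw_\lambda .
\]
It follows that
\begin{equation}\label{eq:mer}
w_\lambda\Bigl(\frac{|\nabla t|^2}{t}+|\nabla\zeta|^2\Bigr)\le C .
\end{equation}
Next we differentiate \eqref{eq:P} implicitly. Using \eqref{eq:Zrho} and \eqref{eq:elem},
\[
|\p_\zeta Z|\le\varrho^{-p}\le|\zeta|^{-\alpha},\qquad |\p_tZ|\le\frac{|Z|\,|h''|}{\varrho^2}\le C .
\]
Write $R=\sqrt{2t}\,\omega$, where $\omega^2=Z^2+\varphi(t-2)+\lambda$. As $\sqrt\varphi$ is smooth, we have $|\nabla\omega|\le|\nabla Z|+C|\nabla t|$. Hence \eqref{eq:mer} implies
\[
w_\lambda\bigl(|\nabla R|^2+|\nabla Z|^2\bigr)\le C|\zeta|^{-2\alpha}.
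\]

\underline{The term $S/s$.}
Since $t(g+\lambda m')\le Cs$,
\[
w_\lambda\frac Ss=\omega^2\,\frac{tw_\lambda}{s}\le C+C\,\frac{\omega^2\kappa'}{s}.
\]
The last quotient vanishes for $t\le1$. It is bounded for $t\ge2$, because then $s\ge\kappa(2)$. If $1<t<2$, we have
\[
g+\kappa+\lambda\le Cs,\qquad |\zeta|\le C(g+\lambda+t-1).
\]
By \eqref{eq:Zrho} and the inequality $2-2\alpha>1$,
\[
\omega^2=Z^2+\lambda\le C\bigl(g+\lambda+(t-1)^{2-2\alpha}\bigr).
\]
Therefore, by \eqref{eq:elem},
\[
\frac{\omega^2\kappa'}{s}\le C+C(t-1)^{2-2\alpha}\frac{\kappa'}{\kappa}\le C(t-1)^{-2\alpha}.\qedhere
\]
\end{proof}

Let $\ell=(R_\Gamma'^2+Z_\Gamma'^2)^{1/2}$. For a profile $m$ we set
\[
\tau:=\frac{m'}{2m},\qquad \mathcal J(m):=2\pi\int_0^1\Bigl(\frac{\ell^2}{\tau}+\tau R_\Gamma^2\Bigr)\dd t .
\]

\begin{proposition}\label{pr:limit}
We have $\bu_0\in H^1(N,\R^3)$ and $H(\det D\bu_0)\in L^1(N)$. If $G$ is a smooth axisymmetric open set with $K\subset G\subset N$, then, as $\lambda\to0$,
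\begin{gather*}
\int_GH(\det D\bu_\lambda)\to\int_GH(\det D\bu_0),\qquad\int_G|D\bu_\lambda|^2\to\int_G|D\bu_0|^2+\mathcal J(m),\\
\int_{X_\lambda(\mathcal R)}|D\bu_\lambda|^2\to\mathcal J(m).
\end{gather*}
\end{proposition}

\begin{proof}
By \eqref{eq:trans}, for each $\gamma<1$ the integral $\int_B|\zeta|^{-\gamma}\dd t\dd z$ is bounded independently of $\lambda$. Since $2\alpha<1$ and $\beta<1$, Lemma \ref{le:bounds} shows that $w_\lambda|D\bu_\lambda|^2$ and $w_\lambda H(\det D\bu_\lambda)$ are bounded in $L^q(B)$ for some $q>1$. In particular $(\bu_\lambda)$ is bounded in $H^1(N)$. The first assertion follows from this and from Fatou's lemma. By Vitali's theorem, it only remains to find the pointwise limits.

On $B\setminus\widehat K$ the two densities converge to those of $\bu_0$. In the interior of $\mathcal R$ we have $g=g'=\kappa=0$, so that
\[
s=\lambda m,\qquad w_\lambda=\lambda m',\qquad \zeta\to1-t>0 .
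\]
Thus $w_\lambda H(\det D\bu_\lambda)\to0$ there. By \eqref{eq:grads},
\[
w_\lambda|\nabla t|^2=\frac1\tau,\qquad \sqrt{w_\lambda}\,(\nabla\zeta+\nabla t)\to0 .
\]
Moreover $w_\lambda S/s=\tau R^2$, and $P_\lambda\to P_0$ in $C^1$ near the point $(t,1-t)$. Hence $w_\lambda|D\bu_\lambda|^2\to\ell^2/\tau+\tau R_\Gamma^2$.

Finally, the characteristic function of $X_\lambda^{-1}(G)$ converges a.e.\ to that of $X_0^{-1}(G)$, and the latter set contains $\mathcal R$. Since $L$ has length one, the three limits follow.
\end{proof}

\begin{lemma}\label{le:conf}
The infimum of $\mathcal J$ over all profiles is $2\Ha^2(\Gamma)$.
\end{lemma}

\begin{proof}
We have $\ell^2/\tau+\tau R_\Gamma^2\ge2\ell R_\Gamma$, with equality when $\tau=\ell/R_\Gamma$, and $\Ha^2(\Gamma)=2\pi\int_0^1\ell R_\Gamma\dd t$. This gives the lower bound. For $\xi\in C_c^\infty((0,1),[0,1])$, take
\[
\tau=\xi\,\frac{\ell}{R_\Gamma}+\frac{1-\xi}{2t},\qquad m(t)=\exp\Bigl(2\int_1^t\tau\Bigr).
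\]
This $m$ is a profile. By convexity in $\tau$,
\[
\mathcal J(m)\le2\Ha^2(\Gamma)+2\pi\int_0^1(1-\xi)\Bigl(2t\ell^2+\frac{R_\Gamma^2}{2t}\Bigr)\dd t .
\]
By \eqref{eq:Gamma}, the last bracket is at most $C(1-t)^{-2\alpha}$, which is integrable. Let $\xi\uparrow1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dip}]
Items i) and ii) follow from Subsection \ref{ss:limit}, Lemma \ref{le:bounds} and Proposition \ref{pr:limit}.

Take an axisymmetric $\vartheta\in C_c^\infty(G,[0,1])$ equal to $1$ near $K$, and set
\[
\tilde\bu_\lambda:=\vartheta\bu_\lambda+(1-\vartheta)\bu_0 .
\]
Recall that $\bu_\lambda\to\bu_0$ in $C^1$ on compact sets disjoint from $K$. So, for small $\lambda$, the map $\tilde\bu_\lambda$ is smooth and axisymmetric and has positive Jacobian everywhere. It is proper, hence a diffeomorphism of $\R^3$. The limits in Proposition \ref{pr:limit} are the same for $\tilde\bu_\lambda$ as for $\bu_\lambda$.

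The set $X_\lambda(\mathcal R)$ is the cylinder $\{s\le\lambda m(1),\ z\in L\}$. Choose profiles $m_n$ with $\mathcal J(m_n)\to2\Ha^2(\Gamma)$, and then $\lambda_n>0$ small enough in terms of $m_n$. The corresponding maps $\bv_n:=\tilde\bu_{\lambda_n}$ satisfy iii) and iv).
\end{proof}

\section{Minimising sequences that create dipoles}\label{se:non}

\subsection{The boundary data}
Let $\Om$ be a ball centred at the origin that contains $\overline N$. Since $K$ is a compact connected null set, there are smooth axisymmetric domains $G_k$ with $K\subset G_k\subset N$ and $|G_k|\to0$. Let $\bb_k$ be any of the diffeomorphisms that Theorem \ref{th:dip} provides for $G=G_k$. Denote by $\B_k$ the class $\B$ for the datum $(\Om,G_k,\bb_k)$, and put
\[
\Lambda:=2\Ha^2(\Gamma).
\]
The next lemma is a variant of the lower bound in \cite{BHMR4} that involves only the Dirichlet term. It rests on the area--energy inequality of \cite{BHMR1}.

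\begin{lemma}\label{le:lower}
If $\bv_k\in\B_k$, then $\displaystyle\liminf_{k\to\infty}\Bigl(\int_{G_k}|D\bv_k|^2+2\|D^s\bv_k^{-1}\|\Bigr)\ge\Lambda$.
\end{lemma}

\begin{proof}
The set $O:=\bb_k(\Om)$ does not depend on $k$, and $|\bb_k(G_k)|=\int_{G_k}\det D\bu_0\to0$. Let $f_k$ and $f$ be the third components of $\bv_k^{-1}$ and $\bu_0^{-1}$. These functions are uniformly bounded and agree a.e.\ outside $\bb_k(G_k)$. Hence $f_k\to f$ in $L^1(O)$.

By Proposition \ref{pr:B} b), $f\in BV(O)$. It is smooth off $\Gamma$ and jumps by one across $\Gamma$, so
\[
|Df|(O)=\int_O|\nabla f|+\Ha^2(\Gamma).
\]
We have $|(\cof\bF)\bm e_3|=|\bF\bm e_1\wedge\bF\bm e_2|\le\frac12|\bF|^2$. Thus the area formula gives
\[
\int_{\bb_k(G_k)}|\nabla f_k|=\int_{G_k}|(\cof D\bv_k)\bm e_3|\le\frac12\int_{G_k}|D\bv_k|^2 .
\]
Consequently,
\[
|Df_k|(O)\le\int_O|\nabla f|+\frac12\int_{G_k}|D\bv_k|^2+\|D^s\bv_k^{-1}\| .
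\]
The lower semicontinuity of the total variation concludes the proof.
\end{proof}

\subsection{Softening along a lacunary sequence of scales}
The following lemma is the core of the argument. Its hypothesis says that a discount on the energy that concentrates at infinitely small scales lowers the infimum by a definite amount.

\begin{lemma}\label{le:soft}
Let $E_0$ and $T_M$, $M\ge1$, be nonnegative real functions on a set. Suppose that $T_M\le2E_0$ and that $T_M$ is nonincreasing in $M$. Let $0<\eta\le1/4$ and $\sigma>0$, and consider finitely many nonempty subsets $\C$ for which
\begin{equation}\label{eq:gap}
\lim_{M\to\infty}\inf_\C(E_0-\eta T_M)<\inf_\C E_0-\eta\sigma .
\end{equation}
Then there is an increasing sequence $M_j\to\infty$, with $M_1$ as large as desired, such that
\[
E_*:=E_0-\eta\sum_{j\ge1}2^{-j}T_{M_j}
\]
has the following properties in each $\C$.
\begin{enumerate}[a)]
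\item $\inf_\C E_*\le\lim_{M}\inf_\C(E_0-\eta T_M)$.
\item Every minimising sequence $(v_n)_n$ for $E_*$ satisfies $\liminf_nT_M(v_n)\ge\sigma$ for every $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
At each step the only requirement on $M_j$ will be that it is large enough. So we may argue with a single set $\C$, over which all infima are taken. Put $\eta_j=2^{-j}\eta$. Once $M_1,\dots,M_j$ have been chosen, define
\[
E_j:=E_0-\sum_{l=1}^j\eta_lT_{M_l},\qquad \phi_j(t):=\lim_{M\to\infty}\inf(E_j-tT_M),\quad0\le t\le2\eta_j .
\]
The limit is nondecreasing in $M$. The assumptions imply $E_j-tT_M\ge0$, so $\phi_j$ is finite. It is concave, being a limit of infima of affine functions of $t$. In particular it is continuous at $\eta_j$. Also, $\phi_j(0)=\inf E_j$.

\underline{Choice of the scales.}
We arrange by induction that
\begin{equation}\label{eq:ind}
\phi_j(\eta_j)<\inf E_j-\eta_j\sigma .
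\end{equation}
For $j=0$ this is \eqref{eq:gap}. If it holds for $j$, concavity gives
\[
\phi_j(\eta_{j+1})\ge\tfrac12\bigl(\phi_j(0)+\phi_j(\eta_j)\bigr)>\phi_j(\eta_j)+\eta_{j+1}\sigma .
\]
Hence, for every sufficiently large $M_{j+1}$,
\[
\inf E_{j+1}=\inf\bigl(E_j-\eta_{j+1}T_{M_{j+1}}\bigr)>\phi_j(\eta_j)+\eta_{j+1}\sigma .
\]
For $M\ge M_{j+1}$ we have $E_{j+1}-\eta_{j+1}T_M\le E_j-\eta_jT_M$. Therefore $\phi_{j+1}(\eta_{j+1})\le\phi_j(\eta_j)$, and \eqref{eq:ind} holds for $j+1$.

\underline{Conclusion.}
If $k>j$, then $E_*\le E_k\le E_j-(\eta_j-\eta_k)T_{M_k}$, and so $\inf E_*\le\phi_j(\eta_j-\eta_k)$. Letting $k\to\infty$ we get
\[
\inf E_*\le\phi_j(\eta_j).
\]
For $j=0$ this is a). On the other hand, $E_*\ge E_j-\eta_jT_{M_{j+1}}$. Combining these two facts with \eqref{eq:ind}, we find that
\[
E_*(v)\ge\inf E_*+\eta_j\bigl(\sigma-T_{M_{j+1}}(v)\bigr)\qquad\text{for all }v\in\C\text{ and all }j .
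\]
Thus $\liminf_nT_{M_{j+1}}(v_n)\ge\sigma$ along any minimising sequence. Since $M_j\to\infty$ and $T_M$ is monotone, b) follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:non}}
Fix $0<\eta\le1/4$ so small that $c_0\eta<\e$ and the closed ball of centre $Q_0$ and radius $c_0\eta$ lies in $\M_i$. Put $\delta=\eta/100$.

\underline{Choice of the datum.}
If $i=1$, let $\mu_*=\lim_{I\to\infty}\Psi_0'(I)$. If $i=2$, let $\mu_*=\mu_0(0)$. In both cases $3/4<\mu_*<5/4$. We may assume that
\begin{equation}\label{eq:rec}
\bigl|Q_0(\bx,\bF)-\mu_*|\bF|^2\bigr|\le\delta|\bF|^2+C_\delta\qquad\text{for all }\bx\in N\text{ and all }\bF .
\end{equation}
For $i=1$ this is automatic. For $i=2$ we first replace all the maps of Theorem \ref{th:dip} by their rescalings $\rho\,\bv(\bx/\rho)$, with $\rho$ so small that $|\mu_0-\mu_*|\le\delta$ on $\rho N$. The rescaling preserves the values of the gradients, so Theorem \ref{th:dip} iii)--iv) and Lemma \ref{le:lower} remain valid for the rescaled sets, with $\Lambda=2\rho^3\Ha^2(\Gamma)$.

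By Lemma \ref{le:lower}, we can fix $k$ so that $G:=G_k$ satisfies
\begin{gather}
C_\delta|G|\le\delta\Lambda,\qquad\int_G\bigl[|D\bu_0|^2+H(\det D\bu_0)\bigr]\le\delta\Lambda,\label{eq:small}\\
\int_G|D\bv|^2+2\|D^s\bv^{-1}\|\ge(1-\delta)\Lambda\qquad\text{for all }\bv\in\B_k .\label{eq:big}
\end{gather}
Our datum is $(\Om,G,\bb_k)$. Let $\C$ be any class with $\A^d_s\subset\C\subset\A^r$, and write $E_0=E_{Q_0}$.

\underline{Choice of the material.}
Regular maps have $D^s\bv^{-1}=0$. Hence \eqref{eq:rec}--\eqref{eq:big} give
\[
\inf_\C E_0\ge(\mu_*-\delta)(1-\delta)\Lambda-\delta\Lambda\ge(\mu_*-4\delta)\Lambda .
\]
The maps $\bv_n$ of Theorem \ref{th:dip} belong to $\C$. By item iii) of that theorem, \eqref{eq:rec} and \eqref{eq:small},
\[
\limsup_nE_0(\bv_n)\le(\mu_*+4\delta)\Lambda .
\]
By item iv), $\liminf_nT_M(\bv_n)\ge\Lambda$ for each $M$. Indeed, for $i=1$ we have $\Theta_M\ge|\bF|^2-2M$ and the cylinders have vanishing volume. For $i=2$ we have $\Theta_M=|\bF|^2$ on the cylinders when $n$ is large. It follows that
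\begin{equation}\label{eq:upper}
\lim_{M\to\infty}\inf_\C(E_0-\eta T_M)\le(\mu_*-\eta+4\delta)\Lambda<\inf_\C E_0-\tfrac9{10}\eta\Lambda .
\end{equation}
Moreover, $T_M\le2E_0$ by \eqref{eq:Q} and \eqref{eq:T}. We apply Lemma \ref{le:soft} to the six standard classes with $\sigma=\frac9{10}\Lambda$, and define
\[
Q:=Q_0-\eta\sum_{j\ge1}2^{-j}\Theta_{M_j}.
\]
Then $Q\in\M_i$, $\|Q-Q_0\|<\e$ and $E_Q=E_*$. Taking $M_1$ large gives the last assertion of the theorem.

\underline{Proof of i).}
If $\bv$ were a minimiser, Lemma \ref{le:soft} b) applied to the constant sequence would give $T_M(\bv)\ge\frac9{10}\Lambda$ for all $M$. But $T_M(\bv)\to0$ by \eqref{eq:T}.

\underline{Proof of ii).}
Let $(\bu_n)_n$ be a minimising sequence with $\bu_n\wto\bu$. By \eqref{eq:T}, \eqref{eq:rec} and \eqref{eq:small},
\[
E_Q(\bu_n)\ge(\mu_*-\eta-\delta)\int_G|D\bu_n|^2-\delta\Lambda .
\]
By Lemma \ref{le:soft} a) and \eqref{eq:upper}, $\inf_\C E_Q\le(\mu_*-\eta+4\delta)\Lambda$. Therefore
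\[
\limsup_n\int_G|D\bu_n|^2\le\frac{\mu_*-\eta+5\delta}{\mu_*-\eta-\delta}\,\Lambda\le\tfrac{11}{10}\Lambda .
\]
By Lemma \ref{le:soft} b), \eqref{eq:T} and a diagonal argument, there are sets $A_n\subset G$ with
\[
|A_n|\to0,\qquad\liminf_n\int_{A_n}|D\bu_n|^2\ge\tfrac9{10}\Lambda .
\]
Setting $D\bu_n$ equal to zero on $A_n$ does not change its weak limit in $L^2$. Hence $\int_G|D\bu|^2\le\frac15\Lambda$. Finally, $\bu\in\B_k$ by Proposition \ref{pr:B} b), so \eqref{eq:big} yields
\[
2\|D^s\bu^{-1}\|\ge\bigl(\tfrac45-\delta\bigr)\Lambda>0 .\eqno\qed
\]

\section{Generic existence of minimisers}\label{se:gen}

For a single datum, the idea is that of the de la Vall\'ee Poussin criterion. Stiffening the material slightly, beyond the strains that matter for one almost minimiser, costs that map almost nothing but penalises every concentration. To treat all data at once we arrange them in countably many precompact families.

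\subsection{Families of data}
There is a countable collection of smooth bounded domains $U$ such that every smooth bounded domain is the image of one of them under an orientation-preserving smooth diffeomorphism of $\R^3$. Indeed, a defining function of the domain can be approximated in $C^1$ by functions from a fixed countable set, and the nearby sublevel sets are carried onto the domain by flows. The same argument works with axisymmetric domains and diffeomorphisms.

Fix such a $U$ and an integer $k$ so large that the $1/k$-neighbourhood $U_k$ of $U$ is smooth. Let $\F$ be the set of pairs $\mathsf d=(\bm\phi,\bm\psi)$ of $C^2$ embeddings of $\overline{U_k}$ with
\[
\|\bm\phi\|_{C^2},\ \|\bm\psi\|_{C^2}\le k,\qquad \det D\bm\phi,\ \det D\bm\psi\ge1/k .
\]
When we deal with an axisymmetric class, we take $U$, $\bm\phi$ and $\bm\psi$ axisymmetric. The set $\F$ is totally bounded for the $C^1$ distance. Each $\mathsf d\in\F$ determines the datum
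\[
\bigl(\bm\phi(U_k),\ \bm\phi(U),\ \bm\psi\circ\bm\phi^{-1}\bigr).
\]
We write $\C(\mathsf d)$ for the corresponding standard class of a given type.

There are countably many families $\F$, and every datum belongs to one of them after $\Om$ is shrunk to a smaller neighbourhood of $\overline{\tOm}$. This shrinking does not change the minimisation problem, since competitors map $\tOm$ onto $\bb(\tOm)$ up to a null set.

\begin{lemma}\label{le:net}
Assume \eqref{eq:doub}. Fix $Q\in\M_i$, a family $\F$, a type of standard class and $\delta>0$. Then one can choose $\bv_{\mathsf d}\in\C(\mathsf d)$, for each $\mathsf d\in\F$, such that
\[
E_Q(\bv_{\mathsf d})\le\inf_{\C(\mathsf d)}E_Q+\delta\qquad\text{and}\qquad\lim_{M\to\infty}\sup_{\mathsf d\in\F}T_M(\bv_{\mathsf d})=0 .
\]
\end{lemma}

\begin{proof}
Given $\mathsf d=(\bm\phi,\bm\psi)$ and $\mathsf d'=(\bm\phi',\bm\psi')$ in $\F$, we transport $\bv\in\C(\mathsf d)$ to
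\[
\bv':=\bm\psi'\circ\bm\psi^{-1}\circ\bv\circ\bm\phi\circ\bm\phi'^{-1}.
\]
This operation preserves diffeomorphisms and weak convergence. By \eqref{eq:doub} it preserves the finiteness of the energy, and by Proposition \ref{pr:B} a) it preserves regular maps. So it is a bijection of $\C(\mathsf d)$ onto $\C(\mathsf d')$.

At corresponding points, $D\bv'=\bm A\,D\bv\,\bm B$. The matrices $\bm A$ and $\bm B$ differ from the identity by at most a constant times the $C^1$ distance $\operatorname{dist}(\mathsf d,\mathsf d')$, and so does the Jacobian of the change of variables. Convexity and \eqref{eq:doub} give
\[
H(\theta J)\le H(J)+C|\theta-1|\bigl(1+H(J)\bigr)\qquad\text{for }\tfrac12\le\theta\le2 .
\]
If $i=1$, the function $\Psi$ is Lipschitz. If $i=2$, the function $\mu$ is uniformly continuous on bounded sets. In either case
\[
E_Q(\bv')\le E_Q(\bv)+o(1)\bigl(1+E_Q(\bv)\bigr),
\]
where $o(1)\to0$ as $\operatorname{dist}(\mathsf d,\mathsf d')\to0$, uniformly in $\bv$, $\mathsf d$ and $\mathsf d'$.

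Testing with $\bm\psi\circ\bm\phi^{-1}$ shows that $\inf_{\C(\mathsf d)}E_Q$ is bounded on $\F$. By the last inequality, it is uniformly continuous on $\F$. Take a sufficiently fine finite net in $\F$, and at each of its points choose a map whose energy is within $\delta/2$ of the infimum. Define $\bv_{\mathsf d}$ by transporting the map chosen at a nearest point of the net. The first claim then holds.

The maps $\bv_{\mathsf d}$ come from finitely many $H^1$ maps through uniformly bi-Lipschitz changes of variables. Hence the functions $|D\bv_{\mathsf d}|^2$ are equi-integrable, and the second claim follows from \eqref{eq:T}.
\end{proof}

\subsection{Proof of Theorem \ref{th:gen}}
Fix a family $\F$, a type of standard class (axisymmetric if $i=2$) and an integer $j\ge1$. Let $\mathcal O$ be the set of $Q\in\M_i$ for which there exist $M\ge1$ and $\delta\in(0,1)$ such that
\begin{equation}\label{eq:O}
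\mathsf d\in\F,\quad\bv\in\C(\mathsf d),\quad E_Q(\bv)\le\inf_{\C(\mathsf d)}E_Q+\delta\qquad\Longrightarrow\qquad T_M(\bv)\le\frac1j .
\end{equation}

\underline{$\mathcal O$ is open.}
By \eqref{eq:Q}, any map whose energy is within $1$ of the infimum satisfies $\int|D\bv|^2\le C_\F$, with a constant that is the same for all materials in $\M_i$ and all $\mathsf d\in\F$. We also have
\[
|E_{Q'}(\bv)-E_Q(\bv)|\le\|Q'-Q\|\int|D\bv|^2 .
\]
So, if \eqref{eq:O} holds for $Q$ and $4C_\F\|Q'-Q\|\le\delta$, then it holds for $Q'\in\M_i$ with the same $M$ and with $\delta/2$.

\underline{$\mathcal O$ is dense.}
Let $Q\in\M_i$. Take $\eta\in(0,1)$ so small that $Q+\eta\Theta_M\in\M_i$ for all $M$, and set $\delta=\eta/(3j)$. Lemma \ref{le:net} provides maps $\bv_{\mathsf d}$ and a number $M$ with $\eta T_M(\bv_{\mathsf d})\le\delta$ for every $\mathsf d\in\F$. Suppose that $\bv\in\C(\mathsf d)$ is within $\delta$ of the infimum of $E_Q+\eta T_M$. Then
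\[
\inf_{\C(\mathsf d)}E_Q+\eta T_M(\bv)\le E_Q(\bv_{\mathsf d})+\eta T_M(\bv_{\mathsf d})+\delta\le\inf_{\C(\mathsf d)}E_Q+3\delta .
\]
Thus $T_M(\bv)\le1/j$. This shows that $Q+\eta\Theta_M\in\mathcal O$, and its distance to $Q$ is at most $c_0\eta$.

\underline{Conclusion.}
Let $\mathcal G_i$ be the intersection of the countably many sets $\mathcal O$. By Baire's theorem it is a dense $G_\delta$ subset of $\M_i$. Let $Q\in\mathcal G_i$, and let $(\bu_n)_n$ be a minimising sequence in a class $\C$ as in the statement. Then \eqref{eq:O} gives $\lim_M\limsup_nT_M(\bu_n)=0$. By Lemma \ref{le:equi} and Proposition \ref{pr:closed}, a subsequence converges weakly to some $\bu\in\A^r$ with $E_Q(\bu)\le\inf_\C E_Q$. This proves i).

If $\C$ is one of the four classes in ii), then $\bu\in\C$, so $\bu$ is a minimiser and $E_Q(\bu_n)\to E_Q(\bu)$. Split $E_Q$ into the integrals of $\frac12|D\bu|^2$, of $Q-\frac12|D\bu|^2$ and of $H(\det D\bu)$. By \eqref{eq:Q} and Proposition \ref{pr:closed}, each of the three is lower semicontinuous along the subsequence. Therefore each converges. In particular $\|D\bu_n\|_{L^2}\to\|D\bu\|_{L^2}$, and the convergence is strong.\qed

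\subsection{The neo-Hookean energy under generic dead loads}
If the material is kept fixed, a dead load can serve as the parameter. The following statement is a direct application of the method of Ekeland and Lebourg \cite{EL}. It needs neither \eqref{eq:a} nor \eqref{eq:doub}.

\begin{proposition}\label{pr:load}
Fix a datum and let $\C$ be $\A^r$ or $\A^w$. For $\bm f$ in a dense $G_\delta$ subset of $H^{-1}(\tOm,\R^3)$, the functional $E(\bu)-\langle\bm f,\bu-\bb\rangle$ has a unique minimiser in $\C$, and every minimising sequence converges strongly to it.
\end{proposition}

\begin{proof}
The infimum $e(\bm f)$ is a concave and locally bounded function on the Hilbert space $H^{-1}$. By Asplund's theorem \cite{Asp}, it is Fr\'echet differentiable on a dense $G_\delta$ set. Let $\bm f$ be a point of this set and let $-\bm w\in H^1_0(\tOm,\R^3)$ be the derivative. If $\bu_n\in\C$ is within $\e_n\to0$ of the infimum, then
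\[
e(\bm f+\bm h)\le e(\bm f)+\e_n-\langle\bm h,\bu_n-\bb\rangle\qquad\text{for all }\bm h\in H^{-1}.
\]
Hence $\langle\bm h,\bu_n-\bb-\bm w\rangle\le\e_n+o(\|\bm h\|)$. Take the supremum over $\|\bm h\|=\rho$ and divide by $\rho$. Letting first $n\to\infty$ and then $\rho\to0$, we obtain $\bu_n\to\bb+\bm w$ strongly in $H^1$. The cofactors are then equi-integrable, and Proposition \ref{pr:closed} shows that $\bb+\bm w$ is a minimiser in $\C$. It is the only one, because the limit does not depend on the sequence.
\end{proof}

\end{document}
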